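\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{defn}{Definition}
\newtheorem*{claim}{Claim}
\newcommand{\e}{\varepsilon}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{The hitting time for spanning tree universality in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for some $c>0$, almost surely the first graph in the random graph process with a Hamilton path contains every spanning tree with maximum degree at most $c\log n/\log\log n$. For bounded degrees this confirms a conjecture of Glebov, Johannsen and Krivelevich, and shows that $\log n/n$ is a sharp threshold. The degree bound is best possible up to the value of $c$. We also determine the hitting time of every comb, and of every cycle factor with girth greater than $2500\log n/\log\log n$.
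\end{abstract}

\section{Introduction}

At what moment does a random graph acquire all the spanning trees with small maximum degree? Write $\TT(n,\Delta)$ for the class of $n$-vertex trees with maximum degree at most $\Delta$, and call a graph \emph{$\TT(n,\Delta)$-universal} if it contains each of them. In the \emph{random graph process}, the edges of $K_n$ are added to the empty graph in a uniformly random order. Glebov, Johannsen and Krivelevich (see \cite{Gle,M19}) predicted that no bounded degree tree appears later than the path.

\begin{conjecture}
For each fixed $\Delta$, almost surely the first graph in the random graph process with a Hamilton path is $\TT(n,\Delta)$-universal.
\end{conjecture}

Hefetz, Krivelevich and Szab\'o~\cite{HKS} showed that a bounded degree spanning tree almost surely appears in $\GG(n,(1+\e)\log n/n)$ if it has linearly many leaves or a bare path of linear length. (A path is \emph{bare} if its interior vertices have degree 2.) Glebov, Johannsen and Krivelevich~\cite{Gle} proved their conjecture for these two classes. Improving on work of Kahn, Lubetzky and Wormald~\cite{KLW}, Montgomery~\cite{M14} reached the probability $(1+\e)\log n/n$ for combs, and for bounded degree trees in which a positive proportion of the vertices lie in teeth of a common length or in bare paths of length $\log^9n$.

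For the whole of $\TT(n,\Delta)$, Montgomery~\cite{M19} proved that $\GG(n,C\log n/n)$ is almost surely universal for some $C=C(\Delta)$. Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} recently showed that one large constant $C$ works for every fixed $\Delta$, and they expect their proof to extend to $\Delta=o((\log\log n)^{1/5})$. We prove the conjecture, and allow much larger degrees.

\begin{theorem}\label{main}
There is some $c>0$ such that, with $\Delta=c\log n/\log\log n$, almost surely the following are equivalent for every graph $G$ in the random graph process.
\begin{enumerate}[label=(\roman*),nosep]
\item $G$ has no isolated vertex and at most two vertices of degree $1$.
\item $G$ has a Hamilton path.
\item $G$ is $\TT(n,\Delta)$-universal.
\end{enumerate}
In particular, $\GG(n,p)$ is almost surely $\TT(n,\Delta)$-universal if $np-\log n-\log\log n\to\infty$.
\end{theorem}

The theorem fails for every $c>1$. Indeed, some tree in $\TT(n,\Delta)$ has a dominating set of size $s=\lceil n/(\Delta-1)\rceil$. If $c>1$ and $p=(1+o(1))\log n/n$, then $\GG(n,p)$ has such a set with probability at most $\binom ns\exp(-(n-s)(1-p)^s)=o(1)$. We do not determine the best value of $c$.

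Trees with more leaves can appear earlier. For $j\mid n$, the comb $\mathrm{Comb}_{n,j}$ is formed by attaching a path of length $j-1$ to each vertex of a path with $n/j$ vertices.

\begin{theorem}\label{combs}
With $\Delta$ as in Theorem~\ref{main}, almost surely the following hold for every graph $G$ in the random graph process with no isolated vertex.
\begin{enumerate}[label=(\roman*),nosep]
\item $G$ contains every tree in $\TT(n,\Delta)$ with at least $n/\log n$ leaves.
\item For each $j\mid n$, $G$ contains $\mathrm{Comb}_{n,j}$ if and only if $G$ has no more vertices of degree $1$ than $\mathrm{Comb}_{n,j}$ has.
\end{enumerate}
\end{theorem}

Factors into cycles of length at least $2\log^9n$ were found at probability $(1+\e)\log n/n$ in~\cite{M14}. The optimal order $\log n/\log\log n$ for the length was reached in~\cite{CLZ}, at probability $C\log n/n$. We obtain the hitting time.

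\begin{theorem}\label{cycles}
Almost surely, the first graph in the random graph process with minimum degree $2$ contains every $2$-regular graph with $n$ vertices and girth greater than $2500\log n/\log\log n$.
\end{theorem}

Following Krivelevich~\cite{Kri}, we finish each embedding with either leaves or bare paths. For leaves, we follow the plan in~\cite{Gle,M19} of covering a prescribed set by their parents. The main new point is to do this when the depth of the tree may be barely larger than the diameter of the graph. For bare paths, we combine matchings with a linking system, as in~\cite{M14b,HMMP,CLZ}. We give a new construction of such a system, using characters of the symmetric group, which needs only a small fraction of the edges.

Section~\ref{prelim} collects our tools. In Section~\ref{almost} we embed trees with very few vertices to spare, in Section~\ref{cover} we cover prescribed vertices, and in Section~\ref{linking} we embed graphs with many long bare paths. The theorems are proved in Section~\ref{proofs}.

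\section{Preliminaries}\label{prelim}

\subsection{Notation}
Let $V=[n]$, $L=\log n$, $L_2=\log L$, $L_3=\log L_2$ and $L_4=\log L_3$, and put
\[
g=\lfloor L/L_2\rfloor,\qquad m=10n/g,\qquad k=2500g,\qquad \e=10^{-6}.
\]
All implicit constants are absolute, $n$ is large, and unimportant rounding is ignored. The \emph{excess} of a graph is its number of edges minus its number of vertices. Rooted trees grow downwards. A \emph{leaf parent} is a neighbour of a leaf, and a set is \emph{separated} if its vertices are pairwise at distance at least 30.

We will list properties (P1)--(P7), which hold almost surely and do not involve $\Delta$, and deduce our embeddings from them deterministically. In doing so we assume that
\begin{equation}\label{Delta}
g/L_3\le\Delta=o(g).
\end{equation}
This is sufficient. If no constant $c$ worked for all large graphs with these properties, there would be a sequence of counterexamples with $\Delta=o(g)$, and we are free to increase $\Delta$. All trees below have maximum degree at most $\Delta$.

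\subsection{Probabilistic results}
Let $G_0,G_1,G_2,G_3$ be independent random graphs on $V$ with edge probabilities $0.01L/n$, $0.97L/n$, $0.01L/n$ and $L/n$. Let $G^-=G_0\cup G_1\cup G_2$ and $G^+=G^-\cup G_3$. We may couple the random graph process so that it passes through $G^-$ and $G^+$. Almost surely $G^-$ has an isolated vertex and $G^+$ has minimum degree at least 2. It is therefore enough to consider graphs $G$ with
\[
G^-\subset G\subset G^+\quad\text{and no isolated vertex.}
\]

Unless we say otherwise, edges and neighbours in $V$ refer to $G_1$. Let $\Gamma(Z)$ be the set of all vertices with a neighbour in $Z$. A vertex is \emph{low} if it has fewer than $L/100$ neighbours, and $V^*$ is the set of vertices which are not low. Let $V_{\rm ex}$ consist of the low vertices and their neighbours in $G^+$.

\begin{lemma}
Almost surely, the following hold.
\begin{enumerate}[label=(P\arabic*)]
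\item $G^+$ has maximum degree at most $10L$. There are at most $n^{0.1}$ low vertices, and they are pairwise at distance greater than $4$ in $G^+$.
\item If a subgraph of $G^+$ has $v$ vertices and excess at least $s\ge1$, then $(n/3vL)^s\le(16L)^v$.
\item For each of a fixed finite list of constants $\delta>0$, there is a constant $\theta>0$ as follows. If every vertex of $Z$ has at least $\delta L$ neighbours in $Y$, then $|Y|\ge\theta\min\{L|Z|,n\}$. No set of $v\in[1,\theta m]$ vertices spans $\delta vL_2$ edges of $G^+$.
\item For every $Z$, $|V\setminus(Z\cup\Gamma(Z))|<\max\{|Z|,\,en\exp(-L|Z|/4n)\}$. In particular, any two disjoint $m$-sets are joined by an edge.
\item For every $Y\neq\emptyset$, at most $|Y|+100n^2/(L|Y|)$ vertices have fewer than $L|Y|/4n$ neighbours in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vertex is low with probability at most $n^{-0.91}$, even if we ignore its edges to four given vertices. Thus (P1) follows from Chernoff's and Markov's inequalities. The expected number of subgraphs with $v$ vertices and excess $s$ is at most $(e^2L)^v(evL/n)^s$. For the least $s$ violating (P2) this is at most $2^{-v}$, and it is $o(1)$ for bounded $v$, so we can sum over $v$.

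For the first part of (P3) we may assume $|Z|\le n/L$ and $|Y|=y=\theta L|Z|$. The expected numbers of violations of the two parts are at most
\[
\sum_y\Big[\Big(\frac{en}y\Big)^2\Big(\frac{4ey}{\delta n}\Big)^{\delta/2\theta}\Big]^y
\quad\text{and}\quad
\sum_v\Big[\frac{en}v\Big(\frac{30v}{\delta m}\Big)^{\delta L_2}\Big]^v,
\]
which are $o(1)$ for small $\theta$. If $y\ge z\ge4(n/L)\log(en/y)$, then the expected number of pairs of disjoint sets with sizes $y,z$ and no edge between them is at most $(en/y)^{-y}$. This gives (P4). Finally, Chernoff's inequality and a union bound over $4^n$ pairs show that disjoint sets $X,Y$ with $L|X||Y|\ge100n^2$ are joined by at least $L|X||Y|/4n$ edges. This gives (P5).
\end{proof}

We record two consequences of (P2). First, for each fixed $C$,
\begin{equation}\label{excess}
\text{a subgraph of $G^+$ with at most $Cg+2$ vertices has excess at most $C$.}
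\end{equation}
Second, with $t_*=\lfloor g(1-8/L_2)\rfloor$,
\begin{equation}\label{paths}
\text{any two vertices are joined by at most $L$ paths of length at most $t_*$.}
\end{equation}
Indeed, choose such paths in turn, each containing a new edge. For $2\le s\le L_2$, the union of the first $s$ has at most $st_*$ vertices and excess at least $s-2$, while (P2) bounds its excess by $s(1-4/L_2)$. We therefore stop with $s\le L_2/2$. All the paths then lie in a graph whose cycle space has at most $2^{L_2/2+1}\le L$ elements.

\subsection{Matchings and random subsets}
The next two lemmas hold in any graph. The first extends \cite[Lemma~3.1]{M14} to several sets at once.

\begin{lemma}\label{clean}
Suppose we have finitely many quadruples $(A_i,B_i,a_i,\lambda_i)$, and that every $a_i$-subset of $A_i$ has at least $2\lambda_ia_i+\sum_{j:A_j\cap B_i\ne\emptyset}a_j$ neighbours in $B_i$. Then there are sets $Z_i\subset A_i$ with $|Z_i|<a_i$ such that every $Z\subset A_i\setminus Z_i$ with $|Z|\le a_i$ has at least $\lambda_i|Z|$ neighbours in $B_i\setminus\bigcup_jZ_j$.
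\end{lemma}
\begin{proof}
Start with empty sets and, while some $Z$ violates the conclusion for some $i$, add it to $Z_i$. Consider the first step, if any, after which some $|Z_i|\ge a_i$. Then $|Z_i|<2a_i$, so $Z_i$ has fewer than $2\lambda_ia_i$ neighbours in $B_i$ apart from the vertices removed before this step. This contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{hall}
Let $P,Y$ be disjoint and let $f:P\to\mathbb N$ have total $f(P)\le|Y|$. Suppose that, for each $Z\subset P$, either $|\Gamma(Z)\cap Y|\ge f(Z)$, or $Y'=Y\setminus\Gamma(Z)$ satisfies $f(\Gamma(Y')\cap P)\ge|Y'|$. Then each $v\in P$ can be given $f(v)$ neighbours in $Y$, disjointly.
\end{lemma}
\begin{proof}
In the second case $f(Z)\le f(P)-|Y'|\le|\Gamma(Z)\cap Y|$, so Hall's condition holds.
\end{proof}

The following is a version of \cite[Lemma~2.4]{HKS} which keeps track of the randomness.

\begin{lemma}\label{split}
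Let $b$ be large. Suppose each vertex of $R$ has between $100r\log b$ and $b$ neighbours in $U$, and each vertex of $U$ has at most $b$ neighbours in $R$. Then there is a random partition of $U$ into $r$ parts, with sizes differing by at most $1$, in which each vertex of $R$ has between $1/2r$ and $2/r$ of its neighbours in $U$ in each part. Any $s$ given vertices lie in $s$ given parts (repetitions allowed) with probability at most $(3/r)^s$.
\end{lemma}
\begin{proof}
Divide $U$ into groups of size $r$, padding the last with dummies, and distribute each group among the parts by an independent uniformly random bijection. By Chernoff's inequality, a vertex of $R$ is badly split with probability at most $2b^{-11}$. Each such event depends on at most $b$ groups, and each group affects at most $b^2$ events. The local lemma applies with all weights $b^{-10}$. Moreover (see~\cite{HSS}), conditioning on the absence of bad events multiplies the probability of an event depending on $s$ groups by at most $(1-b^{-10})^{-sb^2}$. Before conditioning, the probability in the lemma is at most $(e/r)^s$.
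\end{proof}

\begin{lemma}\label{typical}
Let $R$ be a fixed set, and $S$ a random set with $\Prob(Y\subset S)\le(q/n)^{|Y|}$ for all $Y$. Let $\eta=z/n+e\exp(-Lz/4n)$. The probability that some $z$-set $Z\subset R\cup S$ has $|S\setminus(Z\cup\Gamma(Z))|\ge y$ is at most
\[
\big(e(|R|+q)/z\big)^z\,(e\eta q/y)^y.
\]
\end{lemma}
\begin{proof}
Take a union bound over $Z$ and the $y$-subsets of $V\setminus(Z\cup\Gamma(Z))$, a set of size at most $\eta n$ by (P4).
\end{proof}

\subsection{Reservoirs and an absorber}
A set $W\subset V^*$ is a \emph{reservoir} if each vertex of $V^*$ has $\Omega(L)$ neighbours in $W$. A reservoir has size $\Omega(n)$, and by Lemma~\ref{split} it can be split equitably into any bounded number of reservoirs. The sets $A,B$ below are a variant of the matchmakers of~\cite{Gle,M19}. The constants $0<\e_2\ll\e_1\ll1$ will be fixed in Section~\ref{proofs}.

\begin{lemma}
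Almost surely, the following holds.
\begin{enumerate}[label=(P6)]
\item There are disjoint sets $A,B,V_{\rm good}\subset V\setminus V_{\rm ex}$ with $|A|\sim\e_1m$, $|A|-|B|\sim\e_2m$ and $|V_{\rm good}|\sim n$, such that $G_0$ has a perfect matching between $A$ and $B\cup Y$ for every $Y\subset V_{\rm good}$ of size $|A|-|B|$. Moreover, $V_{\rm good}$ has an equitable partition into \emph{main reservoirs} $W_1,\dots,W_{20}$, in each of which every vertex of $V^*$ has at least $L/5000$ neighbours.
\end{enumerate}
These sets can be chosen without revealing $G_2[V^*]$.
\end{lemma}
\begin{proof}
Fix disjoint sets $A_0,B_0$ with sizes $\e_1m$ and $(\e_1-\e_2)m$, and let $m_1=nL_3^2/L$. By a union bound, $G_0$ has an edge between any $m_1$-subset of $A_0$ and any $m_1$-subset of $B_0$. Using Lemma~\ref{clean}, delete fewer than $m_1$ vertices from each to get $A_1,B_1$, so that subsets of either of size at most $m_1$ expand by a factor of 5 into the other in $G_0$. Let $V_1$ be the set of vertices outside $A_0\cup B_0$ with at least $\e_1L_2/20$ $G_0$-neighbours in $A_1$. Almost surely $|V_1|\sim n$. By (P3), subsets of $V_1$ of size at most $2\e_2m$ expand by a factor of 5 into $A_1$ in $G_0$.

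Delete $V_{\rm ex}$ from $A_1,B_1,V_1$ to get $A,B,V_{\rm good}$. By (P1), and as (P2) excludes $K_{2,3}$, each vertex of $V^*$ has at most three $G^+$-neighbours in $V_{\rm ex}$. The expansion factors are thus still at least 2. A subset of $A$ of size greater than $m_1$ misses fewer than $m_1$ vertices of $B$. The set it misses in $B\cup Y$ therefore expands into $A$, as we see from the larger of its two parts, and Lemma~\ref{hall} gives the matching.

As $V_1$ is independent of $G_1$, almost surely no vertex has $L/1000$ neighbours outside $V_1$, so Lemma~\ref{split} gives the partition. All the choices depend only on $G_0$, $G_1$ and the edges at low vertices.
\end{proof}

\subsection{Growing trees and finding paths}
We use the extendability method of Glebov, Johannsen and Krivelevich~\cite{Gle}, which builds on work of Friedman and Pippenger~\cite{FP} and Haxell~\cite{Hax}; see also~\cite{M19,DKN}. We include the proof of the form we need. Given $W\subset V'\subset V$ and $D$, a \emph{scheme} is a set of arcs along edges from $V'$ to $W$, with distinct heads and with all out-degrees at most $2D$.

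\begin{lemma}\label{extend}
Suppose that each $Z\subset V'$ with $|Z|\le\mu$ has at least $2D|Z|$ neighbours in $W$, and at least $N+4D\mu$ if $|Z|=\mu$. Then there is a nonempty family of schemes, closed under deleting arcs, with the following property. If a member has fewer than $N$ arcs and $u\in V'$ has out-degree less than $2D$, then some arc from $u$ can be added to give another member.
\end{lemma}
\begin{proof}
For a scheme with set of heads $H$, let
\[
s(Z)=|(\Gamma(Z)\cap W)\setminus H|-\sum_{v\in Z}(2D-d^+(v)).
\]
Take the schemes with $s(Z)\ge0$ for all $Z\subset V'$ with $|Z|\le2\mu$. This family contains the empty scheme and is closed under deletion. Call such a set $Z$ \emph{tight} if $s(Z)=0$. With fewer than $N$ arcs, tight sets have size less than $\mu$, so by submodularity they are closed under unions. Let $Z$ be the largest tight set avoiding $u$. As $s(Z\cup\{u\})\ge0$, the vertex $u$ has a neighbour $z\in W\setminus(H\cup\Gamma(Z))$. Adding the arc $uz$ keeps $s$ nonnegative.
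\end{proof}

We embed a new neighbour of a vertex placed at $u$ by adding an arc from $u$. We start a new component by adding an arc from any vertex which has not yet served this purpose. Suppose in addition that any two disjoint $M$-subsets of $W$ are joined by an edge. Then we can \emph{link} two embedded vertices of out-degree at most $D$ by a path of any length $l\ge2L/\log D+3$, provided there is room for $4M+l$ more arcs. To do so, grow from them trees with $M$ leaves, at depths $\lfloor(l-1)/2\rfloor$ and $\lceil(l-1)/2\rceil$, take an edge between the two sets of leaves, and delete the unused arcs.

By (P3) and (P4), for some constant $0<\gamma<10^{-4}$, Lemma~\ref{extend} applies with $V'=V^*$ in the following two settings. In both, links of any length between $3g$ and $k$ can be made with $M=m$.
\begin{enumerate}[label=(S\arabic*),nosep]
\item $W$ is a main reservoir, $D=d:=\lfloor\gamma L\rfloor$, $\mu=n/L$ and $N=\gamma n$.
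\item $W\subset V^*$ contains a reservoir, $D\le\Delta$ is large, $\mu=m$ and $N=|W|-5Dm$. For links of length $3g$ we take $D=\Delta$.
\end{enumerate}
Let $\alpha=\gamma/10^4$, and call a tree \emph{small} if it has at most $\gamma n/2$ vertices.

\subsection{Dividing trees}
\begin{lemma}\label{divide}
Let $Q$ be a set of non-root vertices in a rooted tree $T$, and let $q_1,\dots,q_s$ be positive integers with sum at most $|Q|/2$. The edges of $T$ can be partitioned into subtrees $T_1,\dots,T_s$ such that $T_1$ contains the root, the top vertex of each later $T_i$ lies in an earlier subtree, and $T_i$ has at least $q_i$ vertices of $Q$ below its top. Also, a tree with at least $q$ edges can be partitioned into subtrees with between $q$ and $3q$ edges.
\end{lemma}
\begin{proof}
Take a lowest vertex with at least $q_s$ vertices of $Q$ below it. A minimal union $T_s$ of its branches containing $q_s$ of them contains at most $2q_s$. Remove it and repeat, letting $T_1$ be what is left. The second statement is proved in the same way, with $Q$ the set of all non-root vertices.
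\end{proof}

\begin{lemma}\label{cases}
If an $n$-vertex tree $T$ has fewer than $\alpha n$ leaves, then it has $\e m$ separated leaf parents or $n/4k$ disjoint bare paths of length $k$.
\end{lemma}
\begin{proof}
The edges are partitioned into at most $2\alpha n$ maximal bare paths. If those of length at least $4k$ cover $n/2$ edges, then cutting them up gives the second outcome. Otherwise at least $n/10k$ of them have length at least 100. Delete the interiors of these. At least half of the remaining components meet at most two deleted paths. Such a component $C$ has $\sum_{v\in C}(d_T(v)-2)\le0$ and contains a vertex whose degree is not 2, so it contains a leaf of $T$. The parents of these $n/20k\ge\e m$ leaves are separated.
\end{proof}

\section{Almost-spanning trees}\label{almost}

Setting (S2) leaves $\Theta(\Delta m)$ vertices unused, far more than (P6) can absorb. The next lemma closes this gap. As in~\cite{M19}, we push the unused vertices into a small random set, where smaller subsets are joined by edges. We do this repeatedly, after first embedding the vertices of large degree.

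\begin{lemma}\label{fill}
Let $T\in\TT(n,\Delta)$ have fewer than $\alpha n$ leaves and $b\ge\e m$ leaf parents. Form $T'$ by deleting at most $\e m/2$ leaves with distinct parents. Suppose a small subtree $T_0$, containing no leaf of $T$, is embedded in $V^*$. Let $U\subset V^*$ be a set of unused vertices which contains six main reservoirs and has $|U|=|T'|-|T_0|+\delta m$, where $\Omega(1)\le\delta\le\e/10^4$. Then the embedding extends to $T'$ using vertices of $U$.
\end{lemma}
\begin{proof}
Put $m_0=m$, $m_1=nL_3^2/L$, $m_2=m_3=nL_4^2/L$, $h=nL_4^3/L$ and $k_1=3L/L_3$.

\emph{Step 1: large degrees.} Let $f_0$ be the $h$th largest number of leaves at a vertex of $T$, and let $D=\min\{\Delta,\lceil b/h\rceil+f_0+2\}$. Then $D\ge\e m/h=\Omega(L_2/L_4^3)$ and $Dm=o(n)$. Deleting the leaves of $T$ gives a tree with at most $b$ leaves, in which at most $h$ vertices have degree above $b/h+2$. Hence at most $2h$ vertices of $T$ have degree above $D$.

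Root $T$ in $T_0$. Take the root, the vertices of degree above $D$, and at most $h$ non-leaves whose removal leaves components of size at most $n/h$. Close this set under lowest common ancestors to get $H$. Then $|H|=O(h)$, and each component of $T-H$ has one neighbour in $H$ above it and at most one below it. Divide these components into ten groups, each with at most $n/10+L$ vertices.

Let $f=\lfloor D/6\rfloor$ if $f_0\ge D/3$. Otherwise $b\ge hD/2$, and we let $f=1$. In both cases at least $hD/7f$ vertices are adjacent in $T'$ to at least $f$ leaves of $T$. Let $\ell=hD/100\ge100\delta m$. Choose a set $P$ of $\ell/f$ such vertices within the union of $H$ and one group, and delete $f$ of these leaves from each to get $T''$.

Let $F\subset T''$ be the forest induced by $T_0$, the chosen group, $H$ and the neighbours of $H$. Each component of $T''-F$ has at most two neighbours in $F$, and only $O(h)$ have two. If the two are at distance at most $k_1$, add the path between them to $F$. As $h(\Delta+k_1)=o(n)$, we can extend the embedding to $F$ within three main reservoirs, by (S2). Identify $F$ with its image, and remove it from $U$.

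Call the components of $T''-F$ \emph{pieces}, and their neighbours in $F$ \emph{anchors}. Anchors and vertices of pieces have degree at most $D$, and the pieces at one anchor have at most $n/h$ vertices in total. If a piece has two anchors, then the lowest $k_1$ edges of the path between them will be embedded as a link. All other vertices of pieces are \emph{ordinary}, and will be embedded one at a time after their parents. A piece is \emph{good} if at least half of its vertices have an ordinary child. The pieces have at least $0.8n$ vertices, and only leaves of $T''$ and the $o(n)$ vertices on links can lack an ordinary child. Thus the good pieces have at least $n/2$ vertices.

Call the $10^4Dm$ largest good pieces \emph{late} (all of them, if there are fewer). Let $R$ consist of $P$ and the anchors of the late pieces, so that $|R|=O(Dm)$.

\emph{Step 2: small sets.} Choose uniformly random subsets $S_1$, and then $S_2$, of two unused main reservoirs in $U$, with $|S_i|=10^3Dm_{i-1}$. Let $S=S_1\cup S_2$. We may assume that
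\begin{align}
|S\setminus\Gamma(Z)|&\le Dm_1&&\text{for all $Z\subset V$ with $|Z|=m_1$,}\label{J1}\\
|S_2\setminus\Gamma(Z)|&\le Dm_2&&\text{for all $Z\subset R\cup S$ with $|Z|=m_2$.}\label{J2}
\end{align}
Indeed, Lemma~\ref{typical} bounds the failure probabilities by
\[
2L^{m_1}\big(O(L_2)e^{-L_3^2/4}\big)^{Dm_1/4}\quad\text{and}\quad D^{3m_2}\big(O(L_3^2)e^{-L_4^2/4}\big)^{Dm_2/2},
\]
and both are $o(1)$ as $D=\Omega(L_2/L_4^3)$.

Take disjoint sets $U_2,U_3,U_4\subset S_2$ with sizes $|S_2|/2$, $2\ell/3$ and $\ell/2$. Let $U_1$ be the rest of $S$, and let $U_0=U\setminus S$. By \eqref{J2}, and as $m_2=o(h)$, Lemma~\ref{clean} applies to
\[
(R\cup S,\ U_i\cap S_2,\ m_2,\ 4D)\quad(1\le i\le4)\qquad\text{and}\qquad(U_3\cup U_4,\ P,\ 2Dm_2,\ 1/f).
\]
Let it give $Z_1,\dots,Z_5$. Put $Z^*=Z_1\cup\dots\cup Z_4$, $U_i'=U_i\setminus(Z^*\cup Z_5)$ and $P'=P\setminus Z^*$. Pieces with an anchor in $Z^*$ cease to be late. This affects at most $4Dm_2$ pieces, with at most $4m_2n/h=o(n)$ vertices, so the late pieces still have at least $9000Dm$ vertices.

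\emph{Step 3: the pieces.} We embed the pieces one at a time, with the late pieces last, in phases $i=0,1,2,3$. Phase $i$ uses Lemma~\ref{extend} with $W=U_i'$, $\mu=m_i$ and $N=|U_i'|-5Dm_i$; its hypotheses are checked below. Links of length $k_1$ can be made with $M=Dm_i+1$, by (P4), \eqref{J1} and \eqref{J2}. We can therefore continue until no pieces remain or at most $20Dm_i$ vertices of $U_i'$ are unused, and then the phase ends.

Phase 0 is in setting (S2), and begins by restoring the deleted leaves at $P\setminus P'$. From then on, the unused vertices of $U$ outnumber the unembedded vertices of pieces by exactly
\begin{equation}\label{surplus}
f|P'|+\delta m\le1.01\ell<|U_3\cup U_4|.
\end{equation}
Hence the pieces do not run out in phases 0, 1 or 2. Fewer than $9000Dm$ vertices are unused after phase 0, so only late pieces then remain.

For $i\ge1$, let $X$ be the set of unused vertices of $U_{i-1}'$ at the start of phase $i$. If $i=3$, add $Z_5\setminus Z^*$ to $X$. If $i=1$, use \eqref{J1} and Lemma~\ref{clean} to discard fewer than $m_1$ vertices from $X$, so that its subsets of size at most $m_1$ expand by a factor of $4D$ into $U_1'$. Take $V'=X\cup((R\cup S)\setminus Z^*)$. Subsets of $(R\cup S)\setminus Z^*$ of size at most $m_i$ expand by a factor of $4D$ into $U_i'$: this follows from Step 2 up to size $m_2$, and from \eqref{J2} for larger sets when $i=1$. Together with \eqref{J1} and \eqref{J2}, this gives the hypotheses of Lemma~\ref{extend}.

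In phases $i\ge1$ we follow one more rule: \emph{an ordinary vertex is placed on an unused vertex of $X$ whenever its parent is adjacent to one}. We claim that the set $X'\subset X$ left unused has $|X'|<m_i$.

First, at least $100Dm_{i-1}$ vertices are embedded in the phase. For $i=1,2$ this follows from the size of $U_i'$. For $i=3$, the claim for $i=1,2$ and \eqref{surplus} show that the remaining pieces have $\ell/6-\delta m+o(\ell)\in[\ell/7,\ell/5]$ vertices, and so they are all embedded. At least half of the vertices embedded in the phase have an ordinary child. At most $2|X|\le44Dm_{i-1}$ of them lie in $X$ or have a child in $X$. By the rule, the others lie in $U_i'\setminus\Gamma(X')$. There are more than $Dm_i$ of these, so the claim follows from \eqref{J1} or \eqref{J2}.

\emph{Step 4: the leaves.} Let $Y$ be the set of unused vertices in $U_3'\cup U_4'$. Only $O(m_1)=o(m)$ other vertices of $U$ are unused, so $|Y|\ge f|P'|$ by \eqref{surplus}. Let $Z\subset P'$. If $|Z|\le m_2$, then $Z$ has at least $f|Z|$ neighbours in $U_4'\subset Y$. Otherwise $Y'=Y\setminus\Gamma(Z)$ has at most $Dm_2$ vertices, and hence has at least $|Y'|/f$ neighbours in $P'$. Lemma~\ref{hall} now attaches the remaining leaves.
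\end{proof}

\section{Covering prescribed vertices}\label{cover}

Throughout this section, $T$ is a small rooted tree, $Q\subset V(T)$ and $X\subset V^*$. The root is embedded in $V^*\setminus X$. We are given some main reservoirs, which avoid $X$ and the image of the root. To \emph{cover $X'\subset X$ by $Q$} is to extend the embedding to $T$ in $G^-$ so that each vertex of $X'$ receives a vertex of $Q$, and all other new vertices lie in the given reservoirs. For bounded degrees, results of this kind appear in~\cite{Gle,M19}. Let
\[
K=d/\Delta,\qquad j_0=\lceil g\sqrt{L_3}/L_2\rceil,\qquad x_0=n/L^{20j_0}=n^{1-o(1)},
\]
and note that $K/L_2\to\infty$ by \eqref{Delta}.

\subsection{Covering all but $x_0$ vertices}
\begin{defn}
A \emph{$(t,j)$-window} consists of a vertex $a$, its \emph{top}, and the paths from $a$ to some vertices of $Q$, its \emph{targets}, which lie $t+j$ levels below $a$ and have distinct $(j-1)$th ancestors. Windows are \emph{compatible} if any vertex shared by two of them is the top of one and a target of the other.
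\end{defn}

\begin{lemma}\label{round}
There is a constant $C$ as follows. Let $x=|X|$ and $t,j\ge1$ satisfy $t+j\le g/2$, $xd^{j-1}\ge Cn/L$ and $x\max\{1,d^{j-2}\}\le\gamma n/100$. Suppose $T$ has compatible $(t,j)$-windows with at most $b$ targets each, and at least
\[
C\big(x+\Delta n/d^j+bn/d^t\big)
\]
targets in total. Then $\lceil x/2\rceil$ vertices of $X$ can be covered by $Q$ using one main reservoir.
\end{lemma}
\begin{proof}
Work in (S1). From each $v\in X$ grow a tree $T_v$ with all its leaves at depth $j-1$ (if $j=1$, then $v$ itself is the leaf). Make these trees $d$-ary, except that the branching at the last level is reduced uniformly if needed, so that their total number of leaves $s$ satisfies $\min\{xd^{j-1},\gamma n/200\}\le s\le\gamma n/100$.

At any time, let $Y$ be the set of leaves of the trees $T_v$ with $v$ uncovered. Call a vertex \emph{rich} if it has at least $u=\lfloor Ls/8n\rfloor$ neighbours in $Y$. Until we have covered $\lceil x/2\rceil$ vertices, $|Y|\ge s/2$, so by (P5) at most $\gamma n/20$ vertices are not rich.

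Embed $T$ from the top down. As soon as the top $a$ of a window is embedded, grow a complete $d$-ary tree $S$ of depth $t$ from its image. If fewer than half of the leaves of $S$ are rich, then the window \emph{fails}. In this case we keep $S$ in the scheme, but embed the window with new arcs. As $Y$ only shrinks, the trees kept in this way have at most $\gamma n/10$ leaves in total. Thus the scheme always has fewer than $\gamma n$ arcs, and failed windows have at most $bn/d^t$ targets.

Suppose the window does not fail. Select $u$ edges to $Y$ at each rich leaf of $S$. At most nine of the selected edges go to any one $T_v$, since ten would give a subgraph with at most $5g+2$ vertices and excess 8, contrary to \eqref{excess}. Keep one edge for each $T_v$ that is reached. If $n_z$ edges remain at the leaf $z$, then $n_z\le u$, and the average of $n_z$ is at least $u/18$.

Embed the first $t$ levels of the window into $S$ uniformly at random. If a vertex at level $t$ with $f\le\Delta$ targets below it lands on $z$, then we can send $\min\{f,n_z\}\ge fn_z/\max\{\Delta,u\}$ of its paths through distinct trees $T_v$, placing their targets on the vertices $v$. So for some outcome a proportion $\min\{1,u/\Delta\}/18$ of the targets cover new vertices. Use this outcome, and delete the unused arcs of $S$ and of the trees $T_v$ involved.

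We stop covering once exactly $\lceil x/2\rceil$ vertices are covered. As $x\Delta/u=O(x+\Delta n/d^j)$, this must happen if $C$ is large.
\end{proof}

\begin{lemma}\label{approx}
There is a constant $C_1$ such that all but at most $x_0$ vertices of $X$ can be covered by $Q$, using one main reservoir, if either
\begin{enumerate}[label=(\alph*),nosep]
\item $|Q|=\Omega(n)$ and $|X|\le m$, or
\item $Q$ is separated and $|Q|\ge C_1|X|+n/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We halve the number $x$ of uncovered vertices until $x\le x_0$. Each round applies the procedure of Lemma~\ref{round} to the next subtree given by Lemma~\ref{divide}. We keep one scheme throughout, deleting auxiliary arcs after each round. It is enough to check that the numbers $q$ of vertices of $Q$ needed in the rounds sum to at most $|Q|/3$.

We will always have $j\le21j_0$. Unless stated otherwise we take $t=\lceil2jL_2/L_3\rceil=o(g)$, so that $K^t\ge L^{2j}$. To find windows, discard the $n^{o(1)}$ vertices of depth less than $t+j$, keep the most popular depth modulo $t+j$, and keep one target for each $(j-1)$th ancestor. Grouping by $(t+j)$th ancestors gives compatible windows with $b=\Delta^{t+1}$. We lose a factor of $O(t\Delta^{j-1})$.

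In case (a), take the least $j\ge1$ with $xd^{j-1}\ge Cn/L$. Then we need
\[
q=O\big(t(x\Delta^{j-1}+n/K^j)\big).
\]
There are $O(L_3)$ rounds with $j=1$, needing $O(mL_2+nL_2/K)=o(n)$ vertices in total. For each $j\ge2$ there are $O(L_2)$ rounds, in which $x\Delta^{j-1}$ is $O(n/K^{j-1})$ and decreases geometrically. These rounds need $\sum_{j\ge2}O(jL_2n/(L_3K^{j-1}))=o(n)$ vertices.

In case (b), take the least $j$ with $xd^{j-1}>\gamma n/100$, so that $\Delta n/d^j=O(x)$. If $j\le10$, take $t=2$ and give each target its own window, which is possible as $Q$ is separated. These $O(L_2)$ rounds need $O(|X|+L_2n/d^2)$ vertices. If $j>10$, then the loss above is only $O(t\Delta^{j-11})$, as the vertices of $Q$ have distinct 10th ancestors. Since $x\le n/d^{j-2}$, each of these $O(L)$ rounds needs at most $n/L^7$ vertices.
\end{proof}

\subsection{Covering the last vertices}
To finish, we embed part of $T$ randomly so that it passes close to every vertex of the graph. This needs one more property of the random graph.

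Let $W',W''$ be distinct main reservoirs. For each $r\in V^*\setminus W'$, fix a complete $d$-ary tree $\cS_r$ of depth $3g$, with its root labelled $r$ and its other nodes labelled by vertices of $W'$. Choose the labels greedily so that siblings have distinct labels and the labels along each downward branch form a path in $G_1$. By \eqref{paths}, a uniformly random branch of length $t$ from any node ends at any given label with probability at most
\[
\kappa_t=L/d^{\min\{t,t_*\}}.
\]
(If $t>t_*$, condition on all but the last $t_*$ steps.) Consider the following measures $\nu$ on $W'$, of which there are at most $n^6$. Fix a node and a length $t\ge1$. Let $\nu(Y)$ be either the probability that such a branch ends in $Y$, or the probability that it ends in $Y$ and passes through a given label $z$.

For $u\in W''$, consider the ends of the paths of length $j_0-2$ from $u$ in $G_1[W'']$. By \eqref{paths}, there are at least $d^{j_0-2}/L$ of them. Let $B_u$ be the set of their $G_2$-neighbours in $W'$. Given everything but $G_2[V^*]$, this set contains each vertex of $W'$ independently with some probability $\beta_u\ge d^{j_0-2}/200n$. By Chernoff's inequality for weighted sums, each inequality below fails with probability $e^{-\Omega(L^2)}$, so almost surely the following holds.
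\begin{enumerate}[label=(P7)]
\item For all such $W',W'',u$ and $\nu$, with $t$ the length used for $\nu$,
\[
\beta_u\nu(W')/2-L^2\kappa_t\le\nu(B_u)\le2\beta_u\nu(W')+L^2\kappa_t.
\]
\end{enumerate}

\begin{lemma}\label{exact}
If $|Q|\ge n/L^2$ and $|X|\le3x_0$, then $X$ can be covered by $Q$ using three main reservoirs $W,W',W''$.
\end{lemma}
\begin{proof}
\emph{Step 1: choosing subtrees.} Call the $j_0$th ancestors of vertices of $Q$ \emph{ports}, and fix for each port a downward path of length $j_0$ to $Q$. Keep $y_1=n/(L^4\Delta^{j_0})$ ports whose depths are congruent modulo $10g$, and are either all less than $3g$ or all at least $3g$. A \emph{fan} of depth $\tau$ consists of a top vertex and the paths from it to some ports $\tau$ levels below. We will find $M$ disjoint fans of a common depth $\tau$, with $y_0$ ports each, such that $y=My_0$ lies between $y_1/L^{14}$ and $y_1$, and
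\[
\text{(a) $M\ge L^8$ and $\tau=3g$,\qquad or\qquad (b) $M=L^8$ and $g\le\tau\le3g$.}
\]
Furthermore, the fans will be either \emph{incomparable}, meaning that no top lies below another, or \emph{detached}. The latter means that the paths of length $3g$ directly above the tops are disjoint from each other and, apart from the tops, from all the fans and the fixed paths below their ports.

Suppose the ports have depth at least $3g$, and group them into fans by their $3g$th ancestors. By dyadic pigeonholing and trimming, keep $\Omega(y_1/L)$ ports so that all the fans have equally many. The ancestor relation makes the tops into a forest. If a quarter of the tops have no child in this forest, keep these, which are incomparable. Otherwise at least half have exactly one child, and we keep these children. Their fans are detached, since the depths of the tops are congruent modulo $10g$. At least $y_1/L^2$ ports remain, and we have (a) unless fewer than $L^8$ fans remain.

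In all remaining cases, some vertex has at least $y_1/L^{10}$ ports at one level at most $3g$ below it. Consider only its subtree and these ports. Let $y_0=y_1/L^{22}$, and take the lowest vertices with at least $y_0$ ports below them. If there are $M'$ of these, then $y_1/L^{10}\le M'(3g+1)\Delta y_0$, so $L^8$ of them have the same depth. They give incomparable fans of some depth $\tau\le3g$. As $\Delta^{\tau+j_0}\ge n/L^{26}$ and $\log\Delta\le L_2-L_3$, we have $\tau\ge g$, which gives (b).

\emph{Step 2: a random embedding.} Work in (S1) with $W$. If the fans are incomparable, embed all the vertices of $T$ which are not strictly below a top. Otherwise embed the tops as new components. In case (a) let $t'$ be maximal with $Md^{t'}\le n/L$, and in case (b) let $t'=g-t_*$. Grow a complete $d$-ary tree of depth $t'$ from each top, and let $\cR$ be the set of all their leaves. Then $|\cR|\ge e^g$, and in case (a) $|\cR|\ge n/L^2$. Also $h:=\tau-t'\ge t_*$. Attach the first $h$ levels of $\cS_r$ to each $r\in\cR$. Each fan now has a labelled $d$-ary host tree of depth $\tau$, whose branches are paths in $G_1$.

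Embed each fan into its host tree uniformly at random and independently, so that its vertices receive labels. Order the fans. A port is \emph{clean} if no vertex on its path from the top shares its label with another vertex of the same or an earlier fan. The labels embed the union of the paths to the clean ports injectively.

\begin{claim}
For each $u\in W''$, with probability at least $1-n^{-2}$ some clean port has its label in $B_u$.
\end{claim}

To prove this, write $B=B_u$ and $\beta=\beta_u$. As $d^{t_*}=ne^{-O(g)}$ and $j_0L_2/g\to\infty$,
\begin{equation}\label{sizes}
L^2\kappa_h\le e^{-g}\beta,\qquad y\le ne^{-\omega(g)},\qquad\beta y\ge K^{j_0}/L^{O(1)}\ge L^8.
\end{equation}
A vertex of a fan has at most $n_t=\min\{\Delta^t,y_0\}$ descendants $t$ levels below it in the fan, and
\begin{equation}\label{nk}
n_t\kappa_t\le L\max\{K^{-t},e^{-g}\}.
\end{equation}
We use the following observation repeatedly. Suppose the positions of some paths from the tops have been revealed, and $q$ lies $t$ levels below its nearest revealed ancestor $a$. Then $q$ goes to each node $t$ levels below the position of $a$ with conditional probability at most $2/d^t$.

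We first show that the fans are unlikely to block the branches leading to $B$. Choose $r\in\cR$ and a branch of length $h$ from the root of $\cS_r$, both uniformly. This branch has label $z$ at step $t$ with probability at most
\begin{equation}\label{load}
\min\{\kappa_t,\ (10L/d)^t/|\cR|\}\le e^{-g/2},
\end{equation}
where we use the second term for $t\le g/L_3$ and the first otherwise. For $z\in W'$, define the \emph{weight} $w(z)$ so that $\beta w(z)$ is the probability that the branch passes through $z$ and ends in $B$. Other vertices have weight 0. By (P7), \eqref{sizes} and \eqref{load}, $w(z)\le e^{-g/3}$ and $\sum_zw(z)\le3h\le L$.

Let $\Sigma$ be the sum of the weights of the labels of all the vertices of the fans. Given some revealed paths, a revealed vertex $a$ and the vertices whose nearest revealed ancestor is $a$ contribute in expectation at most
\[
\sum_{t\le\sqrt g}\Delta^te^{-g/3}+\sum_{\sqrt g<t\le\tau}2Ln_t\kappa_t\le L^{-20}.
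\]
Thus $\E\Sigma\le L^{-12}$ in case (b). This also holds in case (a), where \eqref{load} gives $\E\Sigma\le ye^{O(g)}/|\cR|$. Given the positions of at most $L$ paths, the expectation of $\Sigma$ is therefore at most $2\E\Sigma+L^2\cdot L^{-20}\le L^{-10}$. Expanding $\Sigma^s$ and revealing the paths to its $s$ factors in turn, we get $\E\Sigma^s\le L^{-10s}$ for $s=\lfloor L\rfloor$. Hence $\Prob(\Sigma>1/10)\le n^{-3}$.

Next, reveal the path to one port, and let $\pi$ be the path formed by its labels. We show that with probability $1-o(1)$ no other vertex of the same fan has its label on $\pi$. A highest such vertex, lying $t$ levels below the revealed path, gives an \emph{ear}: a path of length $t$ with its ends, but no edges or other vertices, on $\pi$. By \eqref{nk}, this happens with $t>g/2$ with probability $o(1)$. Add ears of length at most $g/2$ to $\pi$ in turn, each with a new edge. By \eqref{excess} we stop after at most eight, with a graph of excess at most 7. So there are $O(1)$ such ears, and each is followed with probability $O(n_t/d^t)=O(1/K)$.

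Now reveal the fans in order. Given the earlier fans, let $a_i$ be the probability that a random branch of the $i$th host tree ends in $B$ and avoids their labels. If $\Sigma\le1/10$, then (P7) gives
\[
\sum_ia_i\ge M(\beta/2-L^2\kappa_h-\beta\Sigma)\ge\beta M/3.
\]
Let $Y_i$ count the clean ports of the $i$th fan with labels in $B$. Given the earlier fans, $\E Y_i\ge y_0a_i/2$ by the last paragraph, while (P7) and \eqref{nk} give
\[
\E Y_i^2\le y_0a_i\Big(1+\sum_{t=1}^{\tau}2n_t(2\beta+L^2\kappa_t)\Big)\le y_0a_iL^5(1+\beta y_0).
\]
So $Y_i>0$ with conditional probability at least $y_0a_i/(4L^5(1+\beta y_0))$. If $\Sigma\le1/10$, these probabilities sum to at least $\min\{\beta y,M\}/24L^5\ge L^2$. The probability that they sum to at least $L^2$ while every $Y_i$ is 0 is at most $e^{-L^2}$. This proves the claim.

Fix an outcome which works for every $u\in W''$. Embed the paths to the clean ports by their labels, and delete the unused arcs of the host trees.

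\emph{Step 3: reaching $X$.} For each $v\in X$ choose five neighbours $u\in W''$. Each gives a \emph{route}: a path of length $j_0$ in $G^-$ which starts with $vu$, has its interior in $W''$, and ends at an embedded port. We show, by induction on $|X'|$, that the vertices of any $X'\subset X$ can be given disjoint routes.

Take the union of the routes from $X'$, and repeatedly delete vertices outside $X'$ of degree at most 1. What remains has at most $6j_0|X'|$ vertices. By (P2) and the choice of $x_0$, its excess is less than $|X'|$, so some $v\in X'$ has degree at most 3 in it. One of the routes from $v$ therefore enters a deleted tree attached only at $v$. This route meets no route from $X'\setminus\{v\}$, which completes the induction.

Embed the fixed paths below the ports reached along the chosen routes, so that $X$ is covered. Complete the embedding of $T$ from the top down in $W$. If the tops were embedded as new components, use links for the paths of length $3g$ above them.
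\end{proof}

Dividing $T$ in two with Lemma~\ref{divide}, and applying Lemmas~\ref{approx}(b) and~\ref{exact}, gives the following.

\begin{corollary}\label{sepcover}
If $Q$ is separated and $|Q|\ge5C_1|X|+5n/L$, then $X$ can be covered by $Q$ using four main reservoirs.
\end{corollary}

\section{Linking systems}\label{linking}

Let $w=\lfloor n/5k\rfloor=\Theta(m)$. We first cover a set by $w$ paths with fixed sets of ends. We cannot choose how the ends are paired, but we can make the pairing random.

\begin{lemma}\label{layers}
Every reservoir $W$ contains disjoint $w$-sets $A^-,A^+$ with the following property. If $W\subset U\subset V^*$ and $|U|=tw$, then there is a random partition of $U$ into $w$ paths from $A^-$ to $A^+$, each with $t$ vertices, in which any $s$ given paths all appear with probability at most $(C/g)^{(t-C)s}$, where $C=O(1)$.
\end{lemma}
\begin{proof}
Let $r$ be a sufficiently small constant multiple of $g$, and let $m'=m/L_3$. Lemma~\ref{split} splits $W$ into $r$ parts of size $\Theta(m)$, each larger than $4w$, in each of which every vertex of $V^*$ has $\Theta(L_2)$ neighbours. Let $\Phi$ be the union of the first four parts $\Phi_1,\dots,\Phi_4$. By Lemma~\ref{typical}, we can fix an outcome in which any two disjoint $m'$-subsets of $\Phi$ are joined by an edge. Using Lemma~\ref{split} again, with $b=O(L_2)$, take a $w$-set $A^-\subset\Phi_1$ in which each vertex of $\Phi$ has $\Omega(L_2)$ neighbours. Take $A^+\subset\Phi_3$ similarly. Let $S_0=(\Phi_1\cup\Phi_2)\setminus A^-$ and $S_{r+1}=(\Phi_3\cup\Phi_4)\setminus A^+$.

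Given $U$, split $U\setminus\Phi$ randomly into $S_1,\dots,S_r$ by Lemma~\ref{split}. Condition on the event that, for each $i$, any two disjoint $2m'$-subsets of $\Phi\cup S_i\cup S_{i+1}$ are joined by an edge. By Lemma~\ref{typical}, this has probability at least $1/2$. Split each $S_i$, $0\le i\le r+1$, into $O(1)$ \emph{cells} of size at most $w/2$, so that each vertex of $\Phi\cup S_{i-1}\cup S_i\cup S_{i+1}$ has $\Omega(L_2)$ neighbours in each cell. This is possible by Lemma~\ref{split} with $b=O(L_2)$.

List $A^-$, then the cells of $S_0,\dots,S_{r+1}$ in order, and then $A^+$. Cut this list into $t$ \emph{layers} of $w$ vertices. Each inner layer contains a cell, and two consecutive layers lie in some $\Phi\cup S_i\cup S_{i+1}$. Between consecutive layers, then, all degrees are $\Omega(L_2)$. By (P3), sets of size at most $2m'$ have at least as many neighbours as vertices, so Lemma~\ref{hall} gives a perfect matching. These matchings form the paths.

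All but $O(1)$ layers avoid $\Phi$, and the index of a layer leaves at most three possibilities for the set $S_i$ containing any one of its vertices. The probability bound thus follows from Lemma~\ref{split}.
\end{proof}

We now show that a bounded number of these random pairings can be composed to give every pairing of one parity. We use two facts about the irreducible characters $\chi$ of the symmetric group $\mathfrak S_w$ as $w\to\infty$. Larsen and Shalev~\cite{LS} proved that, uniformly over $\chi$ and over permutations $\sigma$ with at most $f$ fixed points, where $f\ge1$,
\begin{equation}\label{char}
|\chi(\sigma)|\le\chi(1)^{1/2+\log f/(2\log w)+o(1)}.
\end{equation}
Liebeck and Shalev~\cite{LiS} proved that $\sum_{\chi(1)>1}\chi(1)^{-s}=o(1)$ for each fixed $s>0$.

\begin{lemma}\label{mix}
Let $\mu_1,\dots,\mu_{240}$ be probability measures on $\mathfrak S_w$, under each of which any $s$ given points have $s$ given images with probability at most $w^{-s/3}$. Then there are $\pi_1,\dots,\pi_{239}\in\mathfrak S_w$ such that every permutation of one of the two parities has the form $\sigma_1\pi_1\sigma_2\cdots\pi_{239}\sigma_{240}$ with $\mu_i(\sigma_i)>0$ for each $i$.
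\end{lemma}
\begin{proof}
Let $\rho$ be an irreducible unitary representation with character $\chi$ and dimension $D>1$. Write $\hat\mu=\sum_\sigma\mu(\sigma)\rho(\sigma)$, and use the Hilbert--Schmidt norm. Then $\|\hat\mu_i\|^2=\E\chi(\sigma^{-1}\sigma')$, for independent samples $\sigma,\sigma'$ from $\mu_i$. Let $f$ be the number of fixed points of $\sigma^{-1}\sigma'$. For integers $s\ge w^{0.8}$ we have $\Prob(f\ge s)\le\binom wsw^{-s/3}\le w^{-s/10}$. So, except with probability at most $D^{-1/40}$, either $f\le w^{0.8}$ or $w^f\le D^{1/4}$.

In the first case, \eqref{char} bounds the character by $D^{0.9+o(1)}$. In the second case $f\le w/4$ and, as in~\cite{LST}, we restrict $\rho$ to $\mathfrak S_{w-f}$. By the branching rule there are at most $w^f$ constituents, and by \eqref{char} each contributes at most $D^{1/2+o(1)}$. Altogether, $\|\hat\mu_i\|^2\le2D^{39/40}$.

Choose the $\pi_i$ uniformly and independently, and let $\nu$ be the law of the product, given the $\pi_i$. Schur orthogonality gives $\E\|M\rho(\pi)M'\|^2=\|M\|^2\|M'\|^2/D$ for all matrices $M,M'$, so $\E\|\hat\nu\|^2\le2^{240}D^{-5}$. In the inversion formula
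\[
w!\,\nu(\sigma)=\sum_\rho D\operatorname{tr}\big(\hat\nu\rho(\sigma^{-1})\big),
\]
the terms with $D>1$ total at most $\sum D^{3/2}\|\hat\nu\|$ in absolute value, for every $\sigma$. This has expectation $O(\sum D^{-1})=o(1)$, so we can fix the $\pi_i$ to make it less than 1. The trivial and sign representations together contribute at least 1 on one of the two parity classes.
\end{proof}

\begin{prop}\label{bare}
Let $H$ have $n$ vertices and maximum degree at most $\Delta$. Suppose $H$ has at least $n/4k$ disjoint bare paths of length $k$, and that deleting their interiors leaves a forest $F$. Then $G$ contains $H$ if either
\begin{enumerate}[label=(\roman*),nosep]
\item the number of vertices of degree $1$ in $G$ is at most the number of components of $F$ containing a leaf of $H$, or
\item $H$ is a tree with at least $n/L$ leaves.
\end{enumerate}
\end{prop}
\begin{proof}
Move the first and last edge of each path into $F$. We begin by covering the low vertices, whose neighbourhoods in $G$ are disjoint subsets of $V^*\cap V_{\rm ex}$. In case (i), for each vertex of degree 1 in $G$, place a leaf of $H$ on it and the parent of this leaf on its neighbour, using a different component of $F$ each time. Place three middle vertices of a different bare path on each other low vertex and two of its neighbours.

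In case (ii), partition $H$ into $O(1)$ small subtrees, and take one, $T_0$, with $\Omega(n/L)$ leaves of $H$. These have at least $n/L^2$ parents. By Lemma~\ref{exact}, embed $T_0$ without these leaves so that their parents cover one $G$-neighbour of each low vertex, and attach the low vertices as leaves. Move into $F$ the at most $\gamma n/k+O(1)$ paths sharing an edge with $T_0$.

Choose $w$ of the untouched paths to be \emph{special}. Let $t=\lfloor g/2\rfloor$, and take 240 disjoint reservoirs of size $tw$ within one unused main reservoir. Apply Lemma~\ref{layers} to each, with $U$ the reservoir itself, and call the results \emph{blocks}. By \eqref{paths}, a block joins $s$ given pairs of ends with probability at most
\[
\big(L(C/g)^{t-C}\big)^s=n^{-(1/2-o(1))s}\le w^{-s/3}.
\]
So Lemma~\ref{mix} applies to the blocks. Let $W$ be another unused main reservoir, with sets $A^-,A^+$ from Lemma~\ref{layers}.

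Now work in (S2), using all the unused vertices outside $W$ and the blocks. Finish embedding $F$, and embed the non-special paths with links. Using one link, make a cycle $a_1b_1a_2b_2\dots a_{2g}b_{2g}$, and add disjoint edges $a_ib_i$ for $2g<i\le w$. This \emph{switch} has two perfect matchings from $\{a_i\}$ to $\{b_i\}$, which differ by an odd permutation.

Arrange in order the first ends of the special paths, the switch, the 240 blocks, the pair $(A^-,A^+)$, and the last ends of the special paths. Join each of these to the next by $w$ links of length $3g$, using the permutations from Lemma~\ref{mix} between the blocks. The switch and the blocks can then be covered by $w$ paths realising any pairing we choose.

Define $t'$ by $k-2=243\cdot3g+1+240(t-1)+(t'-1)$, so that $t'\ge k/2$. Counting vertices, $W$ and the other unused vertices form a set $U\subset V^*$ of size exactly $t'w$. In particular $|U\setminus W|=\Omega(n)$, so there was room for all the steps above. By Lemma~\ref{layers}, cover $U$ by paths with $t'$ vertices from $A^-$ to $A^+$. Finally, choose the paths through the switch and the blocks so that the two ends of each special path are joined to each other.
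\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{combs} and~\ref{cycles}}\label{proofs}

Two classes of trees remain. For each low vertex $v$, fix a neighbour $v'$ in $G$. By (P1), these are distinct vertices of $V^*\cap V_{\rm ex}$.

\begin{prop}\label{many}
$G$ contains every $T\in\TT(n,\Delta)$ with at least $\alpha n$ leaves.
\end{prop}
\begin{proof}
In this proof, `leaf' means a leaf of $T$. By Lemma~\ref{divide}, take a small subtree with $\Omega(n)$ leaves, root it at a non-leaf, and divide it into $T_1,\dots,T_4$, each with $\Omega(n)$ leaves. Embed $T_1$ without its leaves in $W_1$. By (P4), every $m$-subset of $V$ is adjacent to the parents of all but $2m\Delta=o(n)$ of the leaves in $T_1$. Apply Lemma~\ref{clean} to the bipartite graph joining each of these leaves to the neighbours of the image of its parent. This gives a set $X$ with $|X|<m$ such that every $Y'\subset V\setminus X$ with $|Y'|\le m$ is adjacent to the parents of at least $|Y'|$ leaves in $T_1$.

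We now \emph{hold} a separate leaf for each low vertex and each unused vertex of $X$. That is, we embed the parent of the leaf next to that vertex, and leave the leaf unembedded. Apply Lemma~\ref{approx}(a) to $T_2$ and its leaves, using $W_2$, to cover most of the unused vertices of $(X\cap V^*)\setminus W_2$. Remove the leaves placed on these vertices from the embedding, and hold them. Do the same with $T_3$, $W_3$ and the unused vertices of $X\cap W_2$. At most $2x_0$ unused vertices of $X\cap V^*$ have no held leaf, and by (P3) they can be matched into $W_4$. Apply Lemma~\ref{exact} to $T_4$ without its leaves, using $W_5,W_6,W_7$, to cover their partners and all the vertices $v'$ by parents of leaves in $T_4$. Hold one leaf at each of these parents.

Let $\ell=\Omega(n)$ be the number of leaves which are held or lie in $T_1$, and take a reservoir $W\subset W_8$ with $|W|\le\ell/2$. By (S2), embed all of $T$ apart from these $\ell$ leaves, using unused vertices of $V^*\setminus W$. Let $Y\supset W$ be the set of the $\ell$ vertices still unused, and let $P$ be the set of images of the parents of the missing leaves.

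By (P3), each $Z\subset P$ with $|Z|\le m$ has at least $\Delta|Z|$ neighbours in $W$. If $|Z|>m$, then the set $Y'$ of vertices of $Y$ with no $G$-neighbour in $Z$ has $|Y'|<m$. It is adjacent in $G$ to the parents of at least $|Y'|$ missing leaves: use the held leaves for the low vertices and the vertices of $X$, and the leaves in $T_1$ for the rest. Lemma~\ref{hall}, applied in $G$, completes the embedding.
\end{proof}

\begin{prop}\label{few}
$G$ contains every $T\in\TT(n,\Delta)$ with fewer than $\alpha n$ leaves and at least $\e m$ separated leaf parents.
\end{prop}
\begin{proof}
Take $\e_1=\gamma\e/(1000C_1)$, and $\e_2\le\e/10^5$ small enough for (P6). Neither $\gamma$ nor $C_1$ depends on these constants.

Delete the leaves of $T$, and partition the rest into subtrees with between $\gamma n/10$ and $3\gamma n/10$ edges. One of them, $T_0$, contains a separated set $Q_1$ of at least $\gamma\e m/10$ leaf parents of $T$. As $T_0$ has fewer than $\alpha n$ leaves, it has at least $\gamma n/1000-2\alpha n=\Omega(n)$ edge-disjoint bare paths of length 100. Their midpoints form a separated set $Q_2$. By Lemma~\ref{divide}, divide $T_0$ into two subtrees sharing one vertex, each with at least $|Q_1|/5$ vertices of $Q_1$. Name them $T_1,T_2$ so that $T_2$ contains at least half of $Q_2$. Root both at their common vertex, and embed it in $W_9$.

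Let $X_1=A\cup\{v':v\text{ is low}\}$ and $X_2=V^*\setminus(V_{\rm good}\cup B\cup X_1)$, so that $|X_1|\sim\e_1m$ and $|X_2|=o(n)$. For $i=1,2$, use Corollary~\ref{sepcover} and four of $W_1,\dots,W_8$ to embed $T_i$ so that $X_i$ is covered by $Q_i$. Form $T'$ from $T$ by deleting one leaf at each vertex placed in $X_1$.

The unused vertices are now the low vertices, $B$, and a set $U\subset V_{\rm good}$ with $|U|=|T'|-|T_0|+|A|-|B|$. By Lemma~\ref{fill}, extend the embedding to $T'$ in $U$, leaving a set $Y\subset V_{\rm good}$ of size $|A|-|B|$. The edges $vv'$ and the perfect matching between $A$ and $B\cup Y$ from (P6) supply the deleted leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (iii) implies (ii), and (ii) implies (i). Suppose $G$ satisfies (i), and let $T\in\TT(n,\Delta)$. By Lemma~\ref{cases} and Propositions~\ref{many} and~\ref{few}, we may assume that $T$ has $n/4k$ disjoint bare paths of length $k$. After their interiors are deleted, at least two components meet only one of the paths, and each such component contains a leaf of $T$. So Proposition~\ref{bare}(i) applies. The last statement follows as $\GG(n,p)$ almost surely has minimum degree at least 2 for the given $p$.
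\end{proof}

\begin{proof}[Proof of Theorem~\ref{combs}]
Part (i) follows in the same way, using Proposition~\ref{bare}(ii). The condition in part (ii) is clearly necessary. It is sufficient for $j\in\{1,n\}$ by Theorem~\ref{main}, and for $2\le j\le L$ by part (i). If $L<j<n$, take $\lfloor j/(k+1)\rfloor$ disjoint bare paths of length $k$ in each tooth. Deleting their interiors puts all the leaves in different components, so Proposition~\ref{bare}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cycles}]
A cycle of length $l>k$ contains $\lfloor l/(k+1)\rfloor\ge l/4k$ disjoint paths of length $k$. Take these paths in every cycle, and apply Proposition~\ref{bare}(i).
\end{proof}

\end{document}
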